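\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\Hr}{\overline{\rm H}{}}

\begin{document}

\title[Reduced $\ell^p$-cohomology of amenable groups]
{Non-vanishing of reduced $\ell^p$-cohomology\\ for finitely generated amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

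\begin{abstract}
For every $k\geqslant3$ we construct a finitely generated amenable group whose reduced $\ell^p$-cohomology in degree $k$ is non-zero for all $p>9$. This answers a question of M.~Gromov in the negative. The groups are (locally finite)-by-abelian. The proof takes place in the asymptotic $\ell^p$-complex. Its ingredients are a self-similar polyhedron with prescribed monodromy, a double coset estimate and a percolation argument.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20J06, 20F65, 20F69, 20E22, 43A07.

\vspace*{2mm}\noindent Keywords and Phrases: $\ell^p$-cohomology, amenable group, asymptotic cohomology, locally finite group, wreath product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group and let $p\in(1,+\infty)$. The \emph{$\ell^p$-cohomology} of $G$ is its cohomology with coefficients in the regular representation on $\ell^p(G)$. Dividing cocycles by the closure of coboundaries gives the \emph{reduced} spaces $\Hr^k(G,\ell^p(G))$. They are quasi-isometry invariants \cite{Elek,BR}.

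For $p=2$ they vanish for every infinite amenable group, by a theorem of Cheeger and Gromov \cite{CG}. Gromov asked whether the exponent matters \cite[\S 8.A$_1$]{G}.

\begin{question}\label{question}
Let $G$ be an infinite finitely generated amenable group. Is $\Hr^k(G,\ell^p(G))=\{0\}$ for every $k$ and every $p\in(1,+\infty)$?
\end{question}

The positive answer is often called Gromov's conjecture, see for instance \cite[\S5]{OTY}. We show that it fails in every degree $\geqslant3$.

\begin{theorem}\label{main}
For every integer $k\geqslant3$ there is a finitely generated amenable group $G$ such that
$$\Hr^k\bigl(G,\ell^p(G)\bigr)\neq\{0\}\qquad\text{for all }p\in(9,+\infty).$$
The group $G$ is a semi-direct product of a locally finite normal subgroup by $\Z^D$, for some $D$.
\end{theorem}

The earlier results on Question \ref{question} that we know of are vanishing theorems. In higher degrees, Kappos \cite{Kap} treats groups of type ${\rm FP}_n$ with infinitely many finite conjugacy classes, and groups of polynomial growth. In degree $1$, vanishing was proved by Tessera \cite{T} for a class containing the polycyclic groups, and by Gournay \cite{Gou} for Liouville groups. See \cite{Thom,Har,Tra} for recent work in that degree. Amenability alone does not force vanishing among locally compact groups: the non-unimodular solvable groups isometric to real hyperbolic spaces have non-zero reduced $L^p$-cohomology, by Pansu's computation \cite{P}. But those groups are not quasi-isometric to any discrete amenable group.

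Let us describe the method. Bourdon and R\'emy \cite{BR} identify group $L^p$-cohomology with Pansu's asymptotic $L^p$-cohomology \cite{Pa95}, extending a result of Elek \cite{Elek}. They then study a group extension through cochains on the quotient, with coefficients built from $L^p$ of the kernel. They obtain vanishing in this way. We use the same identification to produce a class, and our group is also an extension.

We build an extension $1\to N\to G\to\Gamma\to1$ and an infinite polyhedron $\Omega=\bigcup_j\Omega_j$ which maps to $\Gamma$. Lifting the block $\Omega_j$ to $G$ produces a finite monodromy group $H_j\subset N$. A cochain on the boundary of $\Omega_j$ with values in $\ell^p(N)$ can be transplanted to $G$, compatibly with the differentials up to a scale $R_j$, provided its values are invariant under a finite group $L_j\subset N$. The asymptotic complex requires no uniformity in the scale, so $R_j$ may tend to infinity as slowly as we wish.

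To pass from one block to the next we sum the coefficient over $L_{j+1}H_{j+1}$, and this creates many unwanted terms. The monodromy spreads each of them over its own double coset of $H_j$. Their sum is then small in $\ell^p$ for $p>9$, although not in $\ell^2$. The resulting class is detected by an $\ell^q$-cycle carried by $\Omega$, which we close up by percolation.

Several devices come from elsewhere. Defining a group by a sparse sequence of finite markings goes back to B.~H.~Neumann \cite{Neu}; compare the diagonal products of \cite{BZ} and the amenable groups of \cite{OOS}. Using the Fourier transform of a group of lamps to isolate prescribed patterns is familiar from the Atiyah problem \cite{Aus,Gra}.

\subsection*{Conventions}
We write $q=p/(p-1)$. Real functions on a group are regarded as formal sums of group elements, and are multiplied by convolution. For a finite subgroup $H$ we set $\mu_H={\bf 1}_H/|H|$, so that $\|\mu_H\|_q=|H|^{-1/p}$.

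\subsection*{Remarks and Questions}
\textbf{1)} Theorem \ref{main} says nothing about degrees $1$ and $2$, or about $p\leqslant9$. We have not tried to optimize the constant $9$.

\textbf{2)} We claim no finiteness property for $G$ beyond finite generation. Is there a finitely presented example? Is there a solvable one?

\subsection*{Organization of the paper}
Section \ref{2} recalls the asymptotic complex and gives a criterion for non-vanishing. The polyhedron is constructed in Section \ref{3} and the group in Section \ref{4}. Section \ref{5} studies the subgroups $H_j$ and $L_j$. The cycle is built in Section \ref{6}. Section \ref{7} builds the cocycle and proves Theorem \ref{main}.

\section{Asymptotic $\ell^p$-cohomology}\label{2}

Let $G$ be a finitely generated group with a left-invariant word metric. Let $AS^{k,p}(G)$ be the space of functions $\alpha:G^{k+1}\to\R$ that are $p$-summable on the set of tuples of diameter $\leqslant R$, for every $R$. It is topologized by the corresponding semi-norms, and carries the differential
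$$(d\alpha)(g_0,\dots,g_{k+1})=\sum_i(-1)^i\alpha(g_0,\dots,\widehat{g_i},\dots,g_{k+1}).$$

\begin{theorem}[\cite{Elek}, {\cite[Th.~3.6]{BR}}]\label{comparison}
The reduced cohomology of $AS^{*,p}(G)$ is topologically isomorphic to $\Hr^*(G,\ell^p(G))$.
\end{theorem}

An \emph{$\ell^q$-cycle} of degree $k$ is an element $z\in\ell^q(G^{k+1})$, supported on tuples of bounded diameter, such that $\partial z=0$. Here $\partial$ is the transpose of $d$.

\begin{lemma}\label{criterion}
If a cocycle $\alpha\in AS^{k,p}(G)$ and an $\ell^q$-cycle $z$ satisfy $\langle\alpha,z\rangle\neq0$, then $\Hr^k(G,\ell^p(G))\neq\{0\}$.
\end{lemma}

\begin{proof}
By H\"older's inequality, pairing with $z$ is continuous on $AS^{k,p}(G)$, and $\langle d\beta,z\rangle=\langle\beta,\partial z\rangle=0$ for $\beta\in AS^{k-1,p}(G)$. Apply Theorem \ref{comparison}.
\end{proof}

\section{A self-similar polyhedron}\label{3}

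From now on we fix $k\geqslant3$, and we set $n=k-1$ and $\lambda=2^{1/(2k)}$.

\subsection*{The block}
Let $E$ be an $n$-simplex. The \emph{block} $\Omega_*$ is obtained from the \emph{trunk} $E\times[0,4]$ by attaching four \emph{tubes} $E\times[0,1]$, two for each index $s\in\{1,2\}$:
\begin{itemize}
\item the \emph{ring} of index $s$, both ends of which are identified with $E\times\{1\}$ by the identity of $E$;
\item the \emph{handle} of index $s$, whose ends are attached affinely to two $n$-simplices of $\partial E\times(2,3)$.
\end{itemize}
The four attaching simplices are disjoint, and the handles are attached so that they form an oriented manifold with the trunk. The \emph{wall} $W_*$ is the union of the lateral boundaries of the trunk and of the tubes, minus the interiors of the attaching simplices. It has dimension $n$. The \emph{entrance} is $E\times\{0\}$ and the \emph{exit} is $E\times\{4\}$. Each tube of index $s$ has four \emph{gates} $E\times\{i/5\}$, $1\leqslant i\leqslant4$, of successive \emph{types} $0,s,0,s$.

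Triangulate $\Omega_*$ linearly, identically on the entrance and on the exit. After barycentric subdivisions, the subsets just named and their unions are full subcomplexes. We may also assume that a simplex meeting the entrance or the exit meets neither the other one nor any tube.

\subsection*{The embedding}
Let $\R^D$ be the direct sum of three coordinate subspaces $P_0,P_1,P_2$ of dimension $n$, of a coordinate line $\R u$, and of coordinate lines spanned by vectors $e_0,e_1,e_2$ and $e_v$. Here $v$ runs over the vertices which lie neither in a gate nor in the exit. We use the $\ell^1$-norm. The \emph{height} $\hgt:\R^D\to\R$ is the sum of the coordinates along the vectors $e_\bullet$.

Let $\iota$ embed the gates of type $c$ affinely and disjointly in $P_c$. Send a vertex $v$ of such a gate to $e_c+\iota(v)$. Send a vertex of the exit to $\lambda e_v$, where $v$ is the corresponding vertex of the entrance. Send every other vertex $v$ to $e_v$, and extend affinely on simplices.

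This map is injective. Indeed, the height of a point is $1+(\lambda-1)t$, where $t$ is its total barycentric weight on the exit. The $e_\bullet$-coordinates then give its weights outside the gates and its total weight on each type of gate. By fullness, the $P_c$-components give the remaining weights. We identify $\Omega_*$ with its image; the tubes lie at height $1$.

Put $\Omega_j=\lambda^j\Omega_*$ and $W_j=\lambda^jW_*$. Consecutive blocks meet exactly along an exit and an entrance. For a large integer $j_0$, set
$$\Omega=\bigcup_{j\geqslant j_0}\Omega_j,\qquad W=\bigcup_{j\geqslant j_0}W_j,$$
where the entrance of $\Omega_{j_0}$ is added to $W_{j_0}$.

A piecewise linear embedding of a finite connected complex is bi-Lipschitz for the path metric. By scaling, there is a constant $c_0$ with the following property. If $x\in\Omega_j$, $x'\in\Omega$ and $|x-x'|\leqslant\lambda^j/c_0$, then $x$ and $x'$ are joined in $\Omega$ by a path of length $\leqslant c_0|x-x'|$, along which the barycentric coordinates vary by at most $c_0\lambda^{-j}|x-x'|$.

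We shall use finitely many inequalities of the form ${\rm const}\cdot i<\lambda^i$, with constants depending only on the block. We take $j_0\geqslant D+20$ so large that they all hold for $i\geqslant j_0-6$.

For $x\in\Omega$, let $\nu(x)$ be a vertex at which the barycentric coordinate of $x$ is largest. The \emph{collar} $C$ is the set of points whose total weight on the vertices outside $W$ is less than $1/(k+1)$. Thus $\nu(C)\subset W$. The \emph{carrier} of a point is the smallest simplex containing it. Finally, $\fl x\in\Z^D$ denotes the coordinatewise integer part.

\section{Construction of the group}\label{4}

We first define a group $\Pi$ by a family of finite markings, and then $G$ as a permutational wreath product over $\Pi$.

\subsection*{Letters and words}
A \emph{letter} is an affine subspace $z+P_c$ with $z\in\Z^D$ and $c\in\{0,1,2\}$. The height is constant on each letter. Let $\cF$ be the free product of groups of order $2$ indexed by the letters, and let $A$ be its abelianization. A word is \emph{even} if it is trivial in $A$.

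The group $\Z^D=\{t^z\}$ acts by translating the letters. The group $\cF\rtimes\Z^D$ is generated by the standard basis of $\Z^D$ and by $P_0,P_1,P_2$. We use these generators in all its quotients. Let
$$\pi:\cF\rtimes\Z^D\longrightarrow\Gamma=A\rtimes\Z^D$$
be the projection. An element $\gamma=bt^z$ of $\Gamma$ is called a \emph{position}, and $z$ is its \emph{head}.

To the gates of type $c$ in $\Omega_j$ we attach the letter $a_{j,c}=\fl{\lambda^j}e_c+P_c$. For $s=1,2$ put $h_{j,s}=(a_{j,0}a_{j,s})^2$, and let $\widetilde H_j\subset\cF$ be generated by these two words. If $x=(y,t)$ is a point of a tube with $t\leqslant4/5$, let $\beta(x)$ be the ordered product of the letters of the gates with $i/5<t$. For all other $x\in\Omega$, let $\beta(x)=1$. Set
$$g_x=\beta(x)\,t^{\fl x}.$$

We shall choose below integers $\rho_j\to\infty$ with
\begin{equation}\label{rho}
\rho_{j_0}=j_0-6,\qquad\rho_{j+1}-\rho_j\in\{0,1\},\qquad\text{hence }\rho_j\leqslant j-6.
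\end{equation}
Put $R_j=\fl{\rho_j/c_1}$, where $c_1\geqslant1$ depends only on the block and is specified in Lemma \ref{transport}. These numbers determine the following objects.
\begin{itemize}
\item $U_j=\{g_xw: x\in\Omega_j,\ |w|\leqslant\rho_j\}\subset\cF\rtimes\Z^D$.
\item An \emph{elementary word of stage $j$} is a word $\beta\kappa\beta^{-1}$ where, for some $x\in\Omega_j$, we have $\beta\in\{1,\beta(x)\}$ and $\kappa$ is an even word in letters at distance $\leqslant\rho_j$ from $\fl x$.
\item $\widetilde K_j\subset\cF$ is generated by the elementary words of stages $\leqslant j+1$.
\item $J_j$ is the finite set of letters at distance $\leqslant\rho_i$ from $\fl x$, for some $x\in\Omega_i$ with $i\leqslant j+3$. Those of height $\geqslant\lambda^{j+1/2}$ form $J_j^+$.
\item The \emph{reserved elements} are the $g_xt^{iu}$ with $x\in C\cap\Omega_j$ and $0\leqslant i\leqslant R_j$, for some $j$. Their images in $\Gamma$ are the \emph{reserved positions}.
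\item $\Theta_j$ is the set of non-reserved positions in $\bigcup_{i\leqslant j+1}\pi(U_i)$, and $\Xi_j=\Theta_{j+1}\setminus\Theta_j$.
\end{itemize}
If $\beta t^z\in U_j$, the heights of the letters of $\beta$ are within $2\rho_j$ of $\hgt(z)$, and $\hgt(z)$ is within $2\rho_j$ of $[\lambda^j,\lambda^{j+1}]$. In particular $\pi(U_i)$ and $\pi(U_j)$ are disjoint if $|i-j|\geqslant2$. Since $\Xi_j\subset\pi(U_{j+2})$, we also have:
\begin{equation}\label{support}
\begin{gathered}
\text{if }bt^z\in\textstyle\bigcup_i\pi(U_i)\text{ has the same head as an element of }\Xi_j,\\
\text{then }b\text{ is supported in }J_j^+.
\end{gathered}
\end{equation}

\subsection*{Markings}
A \emph{marking} is a homomorphism from $\cF$ to a finite group which is non-trivial on finitely many letters only. These letters form its \emph{support}. The \emph{basic} markings count one letter modulo $2$.

For an interval $I\subset\R$, the \emph{truncation} $r_I$ is the endomorphism of $\cF$ that erases the letters whose height is not in $I$. The letters of $\beta(x)$ all have the same height, so $r_I(\widetilde K_j)\subset\widetilde K_j$. A marking is \emph{derived} from $\theta$ if it is obtained by precomposing $\theta$ with a translation and a truncation.

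We define markings $\theta_j$, $j\geqslant j_0$, by induction. Let $\cT_\rho$ be the family of markings derived from the basic ones and from the $\theta_i$ with $i\leqslant\rho$. Let $B^{(\rho)}$ be the quotient of $\cF$ by the intersection of their kernels.

The members of $\cT_\rho$ have $O(|J|^2)$ different restrictions to a non-empty finite set $J$ of letters, with a constant depending on $\rho$. Indeed, there are finitely many of them up to translation. If the support of a translate meets $J$ in letters of two types, then two matched letters determine the translation, because $P_c\cap P_{c'}=\{0\}$. If it meets $J$ in a single type, one matched letter determines the restriction.

By Bertrand's postulate, choose odd primes $\ell_j$ with
$$\log|{\rm SL}_2({\bf F}_{\ell_j})|=4^j+O(1).$$
Let $\Delta_j={\rm GL}_2({\bf F}_{\ell_j})$, and consider its involutions
$$x_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
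x_1=x_0\begin{pmatrix}1&1/2\\0&1\end{pmatrix},\quad
x_2=x_0\begin{pmatrix}1&0\\1/2&1\end{pmatrix}.$$
Let $\delta_j:\cF\to\Delta_j$ send $a_{j,c}$ to $x_c$ and the other letters to $1$. It maps $h_{j,1},h_{j,2}$ to the two standard unipotent generators of ${\rm SL}_2({\bf F}_{\ell_j})$.

Choose finitely many members of $\cT_{\rho_{j+2}}$ so that every member agrees on $J_j$ with one of them. Include among them the basic markings of the letters of $J_j$. Truncate them to $[\lambda^{j+1/2},+\infty)$, and let $\theta_j^\flat:\cF\to B_j^\flat$ be their product. The finite group $T_j=B_j^\flat\times\Delta_{j+1}$ acts on
$$Y_j=\bigl(B_j^\flat/\theta_j^\flat(\widetilde K_j)\bigr)\times\Delta_{j+1},$$
whose base point we denote by $o_j$.

\begin{definition}
The marking $\theta_j:\cF\to\Delta_j^{Y_j}\rtimes T_j$ sends
\begin{itemize}
\item $a_{j,0}$ to the constant function $x_0$;
\item $a_{j,s}$, for $s=1,2$, to the function equal to $x_s$ at $o_j$ and to $1$ elsewhere;
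\item every other letter $a$ to $(\theta_j^\flat(a),\delta_{j+1}(a))\in T_j$.
\end{itemize}
\end{definition}

Let $\theta$ be derived from $\theta_i$. We write $\theta^\flat$ and $\delta$ for the markings derived in the same way from $\theta_i^\flat$ and $\delta_{i+1}$. Then $\theta^\flat$ is a product of members of $\cT_{i-4}$. The letters of the support of $\theta$ that correspond to the $a_{i,c}$ are called \emph{special}. We shall repeatedly use the following \emph{separation property}:
\begin{itemize}
\item two distinct special letters, or two distinct letters in the support of $\delta$, are at distance $\geqslant\lambda^i$;
\item the heights of a special and of a non-special letter in the support of $\theta$ differ by at least $(\lambda^{1/2}-1)\lambda^i$.
\end{itemize}

\subsection*{Choice of the radii}
Once $\theta_i$ and $\Xi_i$ are known for $i\leqslant\rho$, choose $Q(\rho)$ such that:
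\begin{enumerate}
\item[(Q1)] for $i\leqslant\rho$, the support of $\theta_i$ has heights in $[0,Q(\rho)]$;
\item[(Q2)] a finite set $J$ of letters generates a subgroup of $B^{(\rho)}$ of order at most $\exp(Q(\rho)|J|^2)$;
\item[(Q3)] there are at most $Q(\rho)$ families of subsets $X_\gamma\subset Y_i\times\Delta_i$ indexed by the pairs $(i,\gamma)$ with $i\leqslant\rho$ and $\gamma\in\Xi_i$.
\end{enumerate}
For $\rho<j_0$ we take $Q(\rho)=1$. Given $\rho=\rho_{j-1}$, put $\rho_j=\rho+1$ if $\rho+1\leqslant\log j$ and $Q(\rho+1)\leqslant j$. Otherwise put $\rho_j=\rho$. This is not circular, because $\theta_i$ and $\Xi_i$ involve only the radii of index $\leqslant i+3$. We obtain (\ref{rho}), together with
\begin{equation}\label{slow}
\rho_j\to\infty,\qquad\rho_j=O(\log j),\qquad Q(\rho_j)\leqslant j.
\end{equation}

\subsection*{The groups $\Pi$ and $G$}
Let $B$ be the quotient of $\cF$ by the intersection of the kernels of all members of $\bigcup_\rho\cT_\rho$. Put $\Pi=B\rtimes\Z^D$, and let $B_0$ be the kernel of $B\to A$. Denote by $H_j,K_j\subset B_0$ the images of $\widetilde H_j,\widetilde K_j$.

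The group $\Delta_j^{Y_j}\rtimes T_j$ acts on $Y_j\times\Delta_j$ in the usual way. The basic factors of $\theta_j^\flat$ give a map $Y_j\to(\Z/2)^{J_j^+}$, because elementary words are even. For $b\in(\Z/2)^{J_j^+}$, let $O_b$ be the set of all $(y,1)\in Y_j\times\Delta_j$ with $y$ above $b$. We call these sets \emph{plain}. If $\theta_j(\beta)\in T_j$, then $\theta_j(\beta)O_b=O_{b+b'}$, where $b'$ is the image of $\beta$ in $A$, restricted to $J_j^+$.

For $\gamma=bt^z\in\Xi_j$ and $g=\beta t^{z'}\in\Pi$, define
$$\psi_\gamma(g)=\theta_j\bigl(t^{z-z'}\beta\,t^{z'-z}\bigr)\,O_b\subset Y_j\times\Delta_j.$$
This makes sense by (\ref{support}). Let $S$ be the subgroup of all $\kappa\in B_0$ with $\psi_\gamma(\kappa)=\psi_\gamma(1)$ for every $j$ and every $\gamma\in\Xi_j$. Then $gS=g'S$ if and only if $\pi(g)=\pi(g')$ and $\psi_\gamma(g)=\psi_\gamma(g')$ for all $\gamma$. The cosets $gS$ are called \emph{lamps}, and $\pi(g)$ is the position of the lamp. A lamp is \emph{reserved} if it is the coset of a reserved element.

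\begin{definition}
Let $V={\bf F}_2[\Pi/S]$ and $G=V\rtimes\Pi$.
\end{definition}

The group $G$ is generated by the generators of $\Pi$ and by the lamp $\tau=S$. We still write $\pi:G\to\Gamma$ for the projection. Its kernel is $N=V\rtimes B_0$.

\section{Some finite subgroups}\label{5}

In this section we prove that $G$ is amenable and we construct the groups $L_j$. The outcome is Proposition \ref{groups}.

\begin{lemma}\label{flat}
Let $\theta$ be derived from $\theta_i$, and let $g$ be an elementary word of stage $j$ with $\rho_j<i$. Then $\theta(g)=\theta^\flat(g)$.
\end{lemma}

\begin{proof}
Write $g=\beta\kappa\beta^{-1}$. The heights of its letters differ by at most $2\rho_j$, and the letters of $\kappa$ are at mutual distance $\leqslant2\rho_j$. We apply the separation property. If $g$ involves a special letter, it involves no non-special letter of the support, and $\kappa$ involves at most one special letter. As $\kappa$ is even, $\theta(g)=1=\theta^\flat(g)$. Otherwise $\theta(g)=(\theta^\flat(g),\delta(g))$, and $\delta(\kappa)=1$ for the same reason.
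\end{proof}

\begin{corollary}\label{amenable}
The map $K_j\to B^{(\rho_{j+1})}$ is injective. The group $V\rtimes B$ is locally finite, and so $G$ is amenable.
\end{corollary}

\begin{proof}
By the lemma and induction on $i$, an element of $\widetilde K_j$ killed by $\cT_{\rho_{j+1}}$ is killed by every $\cT_i$.

Let $J$ be a finite set of letters, and let $\theta$ be derived from $\theta_i$ with $i$ large. By separation, either $\theta$ is non-trivial on a single letter of $J$, or $\theta=(\theta^\flat,\delta)$ on $J$ with $\delta$ non-trivial on at most one letter. In both cases $\theta$ factors through $B^{(i-1)}$ on $\langle J\rangle$. Hence $J$ generates the same group in $B$ as in some $B^{(\rho)}$, and this group is finite. So $B$ is locally finite, and therefore so is $V\rtimes B$.
\end{proof}

\begin{lemma}\label{H}
\begin{enumerate}
\item Let $\theta$ be derived from $\theta_i$. Then $\theta(\widetilde H_j)\subset T_i$, unless $i=j$, the translation is trivial, and $\theta=\theta_j$ on $\widetilde H_j$. If $i\leqslant j-2$, then $\theta(\widetilde H_j)=\{1\}$.
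\item The map $\delta_j$ induces an isomorphism $H_j\simeq{\rm SL}_2({\bf F}_{\ell_j})$, and $\theta_j$ embeds $H_j$ in the factor $\Delta_j$ at $o_j$.
\item The groups $H_j$ and $K_j$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
A translation can carry $(a_{j,0},a_{j,s})$ to $(a_{i,0},a_{i,s})$ only if $i=j$, as one sees on the $e_0$-coordinate. It then lies in $P_0\cap P_s=\{0\}$. Moreover, a marking which kills one of these two letters kills $h_{j,s}$.

The three letters $a_{j,c}$ have the same height. If one of them is special for $\theta$, then either we are in the exceptional case of (1), or $\theta(\widetilde H_j)=\{1\}=\theta^\flat(\widetilde H_j)$. If none is special, then $\theta=(\theta^\flat,\delta)$ on $\widetilde H_j$. Here $\delta$ is trivial on $\widetilde H_j$, except that for $i=j-1$ it may agree with $\delta_j$. Induction on $i$ gives (1). It also shows that every marking of the family factors through $\delta_j$ on $\widetilde H_j$. Since $\theta_j(h_{j,s})$ is the function supported at $o_j$ with value $\delta_j(h_{j,s})$, we obtain (2).

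For (3), we show by induction on $i$ that $\theta(\widetilde H_j)$ and $\theta(\widetilde K_j)$ commute. We may assume $i\geqslant j-1$, so that $\theta=\theta^\flat$ on $\widetilde K_j$ by Lemma \ref{flat}. Outside the exceptional case, apply the induction hypothesis to $\theta^\flat$. In the exceptional case, $\theta(\widetilde K_j)=\theta_j^\flat(r_I\widetilde K_j)$ is a subgroup of $T_j$ fixing $o_j$. It therefore commutes with the factor at $o_j$.
\end{proof}

\begin{lemma}\label{stabilizer}
If $g\in K_{j+1}H_{j+1}$, then $\theta_j(g)\in T_j$. If moreover $\theta_j(g)$ fixes $o_j$, then $g\in K_j$.
\end{lemma}

\begin{proof}
Represent $g$ by $\kappa h$ with $\kappa\in\widetilde K_{j+1}$ and $h\in\widetilde H_{j+1}$. By the two previous lemmas, $\theta_j(g)=(\theta_j^\flat(\kappa),\delta_{j+1}(h))$. Suppose this fixes $o_j$. Then $h$ is trivial in $B$. After multiplying $\kappa$ by an element of $\widetilde K_j$, we may assume that $\theta_j^\flat(\kappa)=1$. Thus $\kappa$ is killed by every member of $\cT_{\rho_{j+2}}$ supported at heights $\geqslant\lambda^{j+1/2}$.

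Let $\kappa'$ be the truncation of $\kappa$ to heights $\leqslant\lambda^{j+1}$. This erases the elementary words of stage $j+2$, so $\kappa'\in\widetilde K_j$. Let $\theta\in\cT_{\rho_{j+2}}$. By (Q1) and (\ref{slow}), the heights of its support lie in an interval of length $j+2$. If they are all $\leqslant\lambda^{j+1}$, then $\theta(\kappa)=\theta(\kappa')$. Otherwise they are all $\geqslant\lambda^{j+1/2}$. Then $\theta$ and its truncation both kill $\kappa$, and again $\theta(\kappa)=\theta(\kappa')$. By Corollary \ref{amenable}, $\kappa=\kappa'$ in $K_{j+1}$.
\end{proof}

Say that a lamp $gS$ is \emph{plain above $\rho$} if $\psi_\gamma(g)$ is plain for all $\gamma\in\Xi_i$ with $i>\rho$. These plain sets are then determined by $\pi(g)$. For $\gamma'\in\bigcup_j\Theta_j$, let $j(\gamma')$ be the least $j$ with $\gamma'\in\pi(U_j)$. Let $\cS_j$ be the set of lamps whose position $\gamma'$ lies in $\Theta_j$ and which are plain above $\rho_{j(\gamma')+1}$.

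\begin{lemma}\label{lamps}
\begin{enumerate}
\item The set $\cS_j$ contains $gS$ whenever $g\in U_{j'}$, $j'\leqslant j+1$, and $\pi(g)$ is not reserved. It is $K_j$-invariant, and $|\cS_j|\leqslant(j+2)|\Theta_j|$.
\item The group $H_j$ fixes every lamp of $\cS_j$ and every reserved lamp.
\item A non-trivial element of $H_j$ sends every lamp of $\cS_{j+1}\setminus\cS_j$ outside $\cS_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=bt^z\in\Xi_i$, and let $g=\beta t^{z'}$. For $\kappa\in B_0$ we have
\begin{equation}\label{left}
\psi_\gamma(\kappa g)=\theta_i\bigl(t^{z-z'}\kappa\,t^{z'-z}\bigr)\,\psi_\gamma(g).
\end{equation}
If the first factor lies in $T_i$, it preserves each plain set, because $\kappa$ is even.

(1) Suppose $g\in U_{j'}$ and $i>\rho_{j'}$. After translation by $z-z'$, the letters of $\beta$ have height at least $\lambda^{i+2}-2\rho_{i+2}-2\rho_{j'}>\lambda^i$. None of them is special, so $\psi_\gamma(g)$ is plain. Since $j'\leqslant j(\pi(g))+1$, the first claim follows. If $g$ is a reserved element, the term $2\rho_{j'}$ can be replaced by $D$. So all the $\psi_\gamma(g)$ are plain in that case.

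Now let $gS\in\cS_j$, put $m=j(\pi(g))$, and let $i>\rho_{m+1}$. Let $\kappa$ be an elementary word of stage $j'$. If $i>\rho_{j'}$, the first factor of (\ref{left}) lies in $T_i$ by Lemma \ref{flat}. If $i\leqslant\rho_{j'}$, then $j'\geqslant m+2$. The translated letters of $\kappa$ then have height at least
$$\lambda^{j'}-\lambda^{j'-1}-4\rho_{j'}>j'\geqslant Q(\rho_{j'}),$$
so that factor is trivial by (Q1). This proves invariance. The bound on $|\cS_j|$ follows from (Q3) and (\ref{slow}).

(2) Apply (\ref{left}) with $\kappa\in H_j$. If $i\leqslant j-2$, the first factor is trivial. If $i\geqslant j-1$, the set $\psi_\gamma(g)$ is plain. By Lemma \ref{H} it is preserved, except possibly when $i=j$ and $z'=z$. In that case write $\pi(g)=b't^z$. This position is reserved or lies in $\Theta_j$, so it differs from $\gamma$. By (\ref{support}), $\psi_\gamma(g)=O_{b+b'}$ with $b+b'\neq0$. This set misses $\{o_j\}\times\Delta_j$, so $\theta_j(H_j)$ fixes it.

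(3) Such a lamp $gS$ has position $\gamma\in\Xi_j$ and is plain above $j-3$. Hence $\psi_\gamma(g)=O_0$, which contains $(o_j,1)$. For $h\neq1$, the set $\psi_\gamma(hg)=\theta_j(h)O_0$ is not plain.
\end{proof}

We can now define the finite subgroups of $N$
$$L_j={\bf F}_2[\cS_j]\rtimes K_j,\qquad M_j=L_jH_j.$$

\begin{proposition}\label{groups}
\begin{enumerate}
\item We have $L_j\subset L_{j+1}$ and $M_j=L_j\times H_j$. Moreover $\log|L_j|=o(4^j)$.
\item Let $g\in M_{j+1}\setminus L_j$ and $h,h'\in H_j$. If $hgh'\in M_{j+1}$, then $h=h'=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The groups $L_j$ and $H_j$ commute by Lemmas \ref{H} and \ref{lamps}. They intersect trivially because $\theta_j(K_j)\subset T_j$. The block $\Omega_j$ meets $O(\lambda^{jk})=O(2^{j/2})$ unit cubes. By (\ref{slow}), both $|\Theta_j|$ and $|J_j|$ are at most $j^{O(1)}2^{j/2}$. Corollary \ref{amenable}, (Q2) and Lemma \ref{lamps} then give $\log|L_j|\leqslant j^{O(1)}2^j$.

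(2) Write $g=v\kappa$ with $v\in{\bf F}_2[\cS_{j+1}]$ and $\kappa\in K_{j+1}H_{j+1}$. By Lemma \ref{stabilizer}, both $\theta_j(\kappa)$ and $\theta_j(h\kappa h')$ lie in $T_j$. So the product of $h$, placed at $o_j$, and of $h'$, placed at $\theta_j(\kappa)o_j$, is trivial. If these two points differ, then $h=h'=1$.

Otherwise $h'=h^{-1}$ and $\kappa\in K_j$, so $hgh'=(h\cdot v)\kappa$. Since $g\notin L_j$, the vector $v$ involves a lamp of $\cS_{j+1}\setminus\cS_j$. Lemma \ref{lamps}(3) forces $h=1$.
\end{proof}

\section{The cycle}\label{6}

We fix $p\in(9,+\infty)$. We build a chain on a covering of $\Omega$ whose boundary lies over $W$, and we turn it into an $\ell^q$-cycle of $G$.

\subsection*{A covering of $\Omega$}
Let $\widetilde\Omega=N\times\Omega$, made into a covering of $\Omega$ as follows. The \emph{label} $\eta$ of a point $(\eta,x)$ is locally constant, except that it becomes $\eta h_{j,s}$ on passing the fourth gate of a tube of index $s$ in $\Omega_j$. The group $N$ acts on the left. Let $\widetilde W$ be the preimage of $W$, and define
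$$f:\widetilde\Omega\to G,\qquad f(\eta,x)=\eta\,g_x.$$
On crossing any gate, the product $\eta\beta(x)$ is multiplied on the right by the letter of that gate. This letter contains $\fl x$ when $x$ is on the gate. Hence a path of length $t$ which meets at most one gate gives a path of length $O(t+1)$, without $\tau$-edges, in the Cayley graph of $G$.

The Cayley graph of ${\rm SL}_2({\bf F}_\ell)$ for the standard unipotent generators has diameter $O(\log\ell)$, since these graphs are expanders \cite[\S4.4]{Lub}. Write each $h-1$, $h\in H_j$, as a telescoping sum along a shortest word, and average. We obtain $y_{j,s}\in\R[H_j]$ with
\begin{equation}\label{y}
\mu_{H_j}-1=\sum_{s=1,2}y_{j,s}(h_{j,s}-1),\qquad\|y_{j,s}\|_1=O(4^j).
\end{equation}

Put $w_{j_0-1}=1$ and $w_j=w_{j-1}\mu_{H_j}$. To give a piece of $\Omega$ the coefficient $w$ means to take the sum of its lifts, the lift with label $\eta$ having weight $w(\eta)$. For a tube, the label is read at its start. Let $Z$ be the $k$-chain on $\widetilde\Omega$ which over $\Omega_j$ has coefficient
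\begin{itemize}
\item $w_{j-1}$ on the part $E\times[0,1]$ of the trunk;
\item $w_{j-1}y_{j,s}$ on the ring of index $s$;
\item $w_j$ on $E\times[1,4]$ and on the two handles.
\end{itemize}
The boundary terms on $E\times\{1\}$ cancel by (\ref{y}). Those at the ends of the handles cancel because $w_jh_{j,s}=w_j$. Thus $\partial Z$ is supported in $\widetilde W$. For $j>j_0$, every coefficient over $\Omega_j$ has $\ell^q$-norm
\begin{equation}\label{smallZ}
O\bigl(4^j|H_{j-1}|^{-1/p}\bigr).
\end{equation}

Cut $\Omega$ along the unit cubes of $\R^D$ and subdivide barycentrically. This gives the \emph{fine} triangulation, with ordered simplices, of which $O(2^{j/2})$ lie in $\Omega_j$. After subdivision we write $Z=\sum_\sigma Z_\sigma$, where $Z_\sigma$ lies over the fine simplex $\sigma$.

\subsection*{Percolation}
A \emph{site} is a point $\zeta=\fl x$ with $x\in C$. Two sites are \emph{adjacent} if their distance is $\leqslant D$. For each site, choose $x_\zeta\in C$ with $\fl{x_\zeta}=\zeta$, and $j$ with $x_\zeta\in\Omega_j$. Given an integer $r_1$, let $V_\zeta\subset V$ be spanned by the reserved lamps
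$$g_{x_\zeta}t^{iu}S,\qquad0\leqslant i\leqslant\min(r_1,R_j).$$
The heads $\zeta+iu$ are all distinct, so these subgroups form a direct sum $V'=\bigoplus_\zeta V_\zeta$. All but finitely many of them have order $\geqslant2^{r_1}$.

Let $\xi$ be a character of $V'$. A site is \emph{dark} if $\xi$ is trivial on $V_\zeta$, and \emph{lit} otherwise. For the Haar measure, the sites are independent. A \emph{long path} is a path of $j$ distinct sites starting at a site of $W_j$, for some $j$. We call $\xi$ \emph{good} if no long path is entirely dark. Let $m$ be the function on $V'$ whose Fourier transform is the indicator of the good characters.

\begin{lemma}\label{percolation}
If $r_1$ is large enough, then $m\in\ell^q(V')$, and the value $m(1)$ of $m$ at the identity is positive.
\end{lemma}

\begin{proof}
For a finite set $X$ of sites put $\mu_X=\prod_{\zeta\in X}\mu_{V_\zeta}$. The function $m$ is the pointwise limit of the products $\prod(1-\mu_X)$ over larger and larger finite families of long paths. Such a product expands as $\sum_Xc_X\mu_X$, where $X$ runs over unions of long paths. Its Fourier transform takes only the values $0$ and $1$, so M\"obius inversion gives $|c_X|\leqslant2^{|X|}$. Its $\ell^q$-norm is thus at most a constant times $\sum_X\epsilon^{|X|}$, with $\epsilon=2^{1-r_1/p}$.

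Every connected component of $X$ contains a long path. There are at most $c^i$ connected sets of $i$ sites containing a given site, with $c=c(D)$. Therefore
$$\sum_X\epsilon^{|X|}\leqslant\exp\Bigl(\sum_jO(2^{j/2})\sum_{i\geqslant j}(c\epsilon)^i\Bigr),$$
which is finite for large $r_1$. By Fatou's lemma, $m\in\ell^q$.

The number $m(1)$ is the probability that $\xi$ is good. The probabilities that the long paths are dark are less than $1$, and they are summable by the same count. Increasing events are positively correlated under a product measure \cite{Harris}. So $m(1)$ is at least the product of the complementary probabilities, which is positive.
\end{proof}

Fix such an $r_1$. For a good $\xi$, let $X(\xi)$ be the set of sites joined to a site of $W$ by an entirely dark path. A shortest such path from $W_j$ has fewer than $j$ sites. So a fine simplex with a vertex $x$ such that $\fl x\in X(\xi)$ is contained in $C$. Remove all these simplices from $Z$, and call the remaining chain $Z^\xi$.

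A face in the support of $\partial Z^\xi$ has no vertex whose site is in $X(\xi)$. It lies either over $W$ or over a face of a removed simplex. In both cases:
\begin{equation}\label{lit}
\text{its vertices project into }C\text{, and their sites are lit.}
\end{equation}

Let $m_\sigma$ be the function on $V'$ whose Fourier transform is the indicator of the good $\xi$ for which $\sigma$ is not removed. For $\sigma\subset\Omega_j$ and $\xi$ good, removal depends on $O(j^D)$ sites only. Hence $m_\sigma$ is the product of $m$ with an element of $\R[V']$ of $\ell^1$-norm $2^{O(j^D)}$.

\subsection*{Closing the chain}
Let $V_0\subset V$ be the finite group spanned by the lamps $wS$ with $w\in\Pi$ and $|w|\leqslant r_2$. Let $\Av$ be the chain map which replaces each entry $g$ of a tuple by the uniform measure on $gV_0$. It commutes with left translations. Define
$$z=\sum_\sigma m_\sigma\cdot\Av(f_*Z_\sigma).$$

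\begin{proposition}\label{cycle}
If $r_2$ is large enough, then $z$ is an $\ell^q$-cycle of degree $k$.
\end{proposition}

\begin{proof}
The tuples involved have bounded diameter. For $w\in\R[B_0]$ we have $\|m_\sigma w\|_q=\|m_\sigma\|_q\|w\|_q$. By (\ref{smallZ}), the terms over $\Omega_j$ have total norm at most $2^{O(j^D)}\exp(-4^{j-1}/p)$. Hence $z\in\ell^q$.

Let $\tilde e$ be a fine face occurring in $Z$, with a vertex over $C$ whose site is $\zeta$. All labels in $Z$ lie in the group generated by the $H_j$. This group fixes $V_\zeta$ pointwise, by Lemma \ref{lamps}. Each vertex $\tilde x$ of $\tilde e$ is at bounded distance from a lift of $x_\zeta$, whose label lies in the same group. So $f(\tilde x)^{-1}V_\zeta f(\tilde x)\subset V_0$ if $r_2$ is large enough, uniformly in $\tilde e$. Consequently $\Av(f_*\tilde e)$ is invariant under left translation by $V_\zeta$.

Now $\partial z=\sum_{\tilde e}m_{\tilde e}\cdot\Av(f_*\tilde e)$. The Fourier transform of $m_{\tilde e}$ at a good $\xi$ is the coefficient of $\tilde e$ in $\partial Z^\xi$, and it is zero at the other characters. By (\ref{lit}), either $m_{\tilde e}=0$, or $\tilde e$ is as above and $m_{\tilde e}\,\mu_{V_\zeta}=0$. So every term vanishes.
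\end{proof}

\section{The cocycle}\label{7}

We construct an almost closed cochain on $\widetilde W$, transplant it to $G$, and pair its differential with $z$.

\subsection*{The coefficients}
Define non-negative, finitely supported functions on $N$ by
$$v_{j_0}={\bf1}_{M_{j_0}},\qquad v_{j+1}=\frac{v_j\,{\bf1}_{M_{j+1}}}{|L_j|}.$$
Then $v_j$ is right $M_j$-invariant, $v_j(1)>0$, and $\|v_j\|_1=|L_j|\prod_{i\leqslant j}|H_i|$.

\begin{lemma}\label{dilution}
The function $\varepsilon_j=v_{j+1}\mu_{H_j}-v_j$ is non-negative, and
$$\log\|\varepsilon_j\|_p\leqslant\Bigl(\frac6p-\frac23+o(1)\Bigr)4^j.$$
\end{lemma}

\begin{proof}
Since $v_j$ is right invariant under $L_j\times H_j$, we have
$$\varepsilon_j=\frac{v_j\,\chi}{|L_j|},\qquad\text{where }\chi=\mu_{H_j}\,{\bf1}_{M_{j+1}\setminus L_j}\,\mu_{H_j}.$$
By Proposition \ref{groups}(2), the products $hgh'$ with $h,h'\in H_j$ and $g\in M_{j+1}\setminus L_j$ are pairwise distinct. So $\chi$ takes the value $|H_j|^{-2}$ on at most $|H_j|^2|M_{j+1}|$ points, and vanishes elsewhere. Young's inequality gives
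$$\|\varepsilon_j\|_p\leqslant|M_{j+1}|^{1/p}\,|H_j|^{2/p-2}\prod_{i\leqslant j}|H_i|.$$
By Proposition \ref{groups}(1), the logarithm of the right-hand side is $\bigl(\frac4p+\frac2p-2+\frac43+o(1)\bigr)4^j$.
\end{proof}

The constant $\frac6p-\frac23$ is negative because $p>9$.

Fix a large integer $j_1$. Put $v_j'=v_j$ for $j>j_1$ and $v_j'=0$ otherwise, and let $\varepsilon_j'=v_{j+1}'\mu_{H_j}-v_j'$. Thus $\varepsilon'_j\geqslant0$ for all $j$, $\varepsilon'_{j_1}\geqslant v_{j_1}$, and $\varepsilon_j'=\varepsilon_j$ for $j>j_1$.

We return to the original triangulation. Choose an $n$-simplex of $W_*$ in $\partial E\times(1,2)$, oriented as part of the boundary of the trunk, and let $\sigma_j$ be its copy in $W_j$. Denote by $\varepsilon'_j\sigma_j^*$ the cochain with value $\varepsilon'_j(\eta)$ on the lift of $\sigma_j$ labelled $\eta$, and with value $0$ elsewhere.

\begin{lemma}\label{omega}
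There is an alternating $(n-1)$-cochain $\omega$ on $\widetilde W$ such that $d\omega=\sum_j\varepsilon_j'\sigma_j^*$. Over $W_j$, it is finitely supported and invariant under right multiplication of the labels by $L_j$.
\end{lemma}

\begin{proof}
A path in the dual graph of an oriented triangulated $n$-manifold defines an $(n-1)$-cochain, which counts the signed crossings of the faces. We choose the sign so that its differential is the initial simplex minus the final one. Fix a face in the boundary of the entrance, and the corresponding face in the exit. Since $n\geqslant2$, removing the attaching simplices does not disconnect the lateral boundary of the trunk. Over $W_j$ we use the lifts of the following paths:
\begin{itemize}
\item a path along the trunk from the entrance face to $\sigma_j$, crossing $\partial E\times\{1\}$ once, at a face $e$, with coefficient $v_j'$;
\item a path through each ring from $e$ back to $e$, with coefficient $v_j'$;
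\item a path along the trunk from $\sigma_j$ to the exit face, with coefficient $v'_{j+1}$;
\item a loop at $\sigma_j$ through the handle of index $s$, with coefficient $-v'_{j+1}y_{j,s}$.
\end{itemize}
The paths of the last two kinds avoid $\partial E\times\{1\}$. The face $e$ and the faces shared by consecutive blocks are counted once. The values on $e$ prescribed by the two ends of a ring agree, because $v_j'h_{j,s}=v_j'$. So $d\omega$ vanishes except over $\sigma_j$. There, by (\ref{y}), it equals
$$v_{j+1}'-v_j'+\sum_sv_{j+1}'y_{j,s}(h_{j,s}-1)=\varepsilon_j'.$$
All coefficients lie in $v_j'\R[H_j]+v_{j+1}'\R[H_j]$, so they are right $L_j$-invariant.
\end{proof}

\subsection*{Transplanting to $G$}
Since $L_j$ commutes with $H_j$, right multiplication of labels is an action of $L_j$ on the part of $\widetilde\Omega$ lying over the simplices that meet $\Omega_j$. The quotient is again a covering, and $\omega$ descends to it over $W_j$. For $\tilde x\in\widetilde\Omega$ above $x$, let $\tilde\nu(\tilde x)$ be the lift of $\nu(x)$ in the carrier of $\tilde x$.

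\begin{lemma}\label{transport}
Let $\tilde x,\tilde x'\in\widetilde\Omega$, with $x\in\Omega_j$ and $R_j\geqslant10$. Suppose that $f(\tilde x)$ and $f(\tilde x')$ are joined in the Cayley graph of $G$ by a path of length $\leqslant11R_j$ with no $\tau$-edge over a reserved position. Then $\tilde\nu(\tilde x')$ is, modulo $L_j$, a vertex of the carrier of $\tilde x$.
\end{lemma}

\begin{proof}
We have $|x-x'|\leqslant11R_j+2D$. Join $x$ to $x'$ by a path of length $O(R_j)$ in $\Omega$, and lift it from $\tilde x$ to a point $\tilde x''$. The barycentric coordinate of $x'$ at $\nu(x')$ is at least $1/(k+1)$, so that coordinate stays positive along the path. Hence $\tilde\nu(\tilde x'')$ is a vertex of the carrier of $\tilde x$.

Concatenating the two paths gives $f(\tilde x')=f(\tilde x'')w$, where $\pi(w)=1$ and $w$ is a word of length $\leqslant cR_j$. Here $c\geqslant1$ depends only on the block. We take $c_1=2c$, so that this length is at most $\rho_j-1$. The labels of $\tilde x''$ and $\tilde x'$ differ on the right by $g_{x'}wg_{x'}^{-1}$.

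We have $x'\in\Omega_{j'}$ with $|j'-j|\leqslant1$. The $\Pi$-component of $g_{x'}wg_{x'}^{-1}$ is an elementary word of stage $j'$. Its $V$-component is a sum of lamps $gS$ with $g\in U_{j'}$, one for each $\tau$-edge, and their positions are not reserved. By Lemma \ref{lamps}(1), this element belongs to $L_j$.
\end{proof}

For $\gamma\in\Gamma$, let $\operatorname{dist}(\gamma)$ be its distance to $\{\pi(g_x):x\in C\}$. Choose $x_\gamma\in C$ and $u_\gamma\in\Pi$ with $\gamma=\pi(g_{x_\gamma}u_\gamma)$ and $|u_\gamma|=\operatorname{dist}(\gamma)$. The \emph{stage} of $\gamma$ is the least $j$ with $x_\gamma\in\Omega_j$. Put $\varphi(\gamma)=1$ if $\operatorname{dist}(\gamma)\leqslant4R_j$ for this $j$, and $\varphi(\gamma)=0$ otherwise. We pull these notions back to $G$.

Each $g\in G$ above $\gamma$ can be written $g=f(\tilde x)u_\gamma$ for a unique $\tilde x$ above $x_\gamma$. Set $\tilde\nu(g)=\tilde\nu(\tilde x)$. This is a vertex of $\widetilde W$, and we denote its projection to $W$ by $\nu(g)$.

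For an alternating cochain $\vartheta$ on $\widetilde W$, let $\vartheta^\sharp(g_1,\dots,g_l)$ be the value of $\vartheta$ on the lift of $(\nu(g_1),\dots,\nu(g_l))$ that starts at $\tilde\nu(g_1)$. It is $0$ if these vertices do not span a simplex. Define
$$F(g_0,\dots,g_n)=\bigl(\varphi(g_1)-\varphi(g_0)\bigr)\,\omega^\sharp(g_1,\dots,g_n),\qquad\alpha=-dF,$$
and
$$\alpha_j(g_0,\dots,g_k)=\bigl(\varphi(g_1)-\varphi(g_0)\bigr)\,(\varepsilon_j'\sigma_j^*)^\sharp(g_1,\dots,g_k).$$

Call a finite subset of $G$ \emph{$j$-small} if $R_j\geqslant10$, its diameter is $\leqslant R_j$, and it contains both a point of stage $j$ with $\varphi=1$ and a point with $\varphi=0$. Its points have stages between $j-1$ and $j+1$, and they satisfy $\operatorname{dist}\leqslant5R_j$. One of them has $\operatorname{dist}>4R_j-4$. So the geodesics between its points stay in $\{\operatorname{dist}>2R_j\}$, whereas the nearby reserved positions have $\operatorname{dist}\leqslant R_j+1$.

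Lemma \ref{transport} therefore applies, and since $W$ is full we obtain:
\begin{equation}\label{simplex}
\text{modulo }L_j\text{, the map }\tilde\nu\text{ sends a }j\text{-small set into a simplex over }W_j.
\end{equation}

\begin{proposition}\label{cocycle}
The function $\alpha$ is a cocycle in $AS^{k,p}(G)$, and $\alpha=\alpha_j$ on $j$-small tuples.
\end{proposition}

\begin{proof}
Clearly $d\alpha=0$. By (\ref{simplex}), on a $j$-small tuple $F$ is the cup product of $d\varphi$ with the pull-back of $\omega$ by a simplicial map. The Leibniz rule and Lemma \ref{omega} give $\alpha=\alpha_j$ there.

Fix $R$, and consider the tuples of diameter $\leqslant R$. If $\varphi$ is constant on such a tuple, then $\alpha$ vanishes on it. The remaining tuples that are not small lie over a finite subset of $\Gamma$, because $R_j\to\infty$. Since $\omega$ is finitely supported over each block, $\alpha$ is non-zero on only finitely many of them.

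At most $j^{O(1)}2^{j/2}$ positions of stage $j$ have $\varphi=1$. Over a given position, $\tilde\nu$ is a bijection onto the lifts of one vertex. So the sum of $|\alpha|^p$ over the $j$-small tuples of diameter $\leqslant R$ is at most $c(R)\,j^{O(1)}2^{j/2}\|\varepsilon_j'\|_p^p$. This is summable in $j$, by Lemma \ref{dilution}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G=(V\rtimes B)\rtimes\Z^D$ is finitely generated, and it is amenable by Corollary \ref{amenable}. By Lemma \ref{criterion} and Propositions \ref{cycle} and \ref{cocycle}, it remains to show that $\langle\alpha,z\rangle\neq0$.

Let $r$ bound the diameters of the sets $\bigcup_if(\tilde x_i)V_0$, where the $\tilde x_i$ are the vertices of a fine simplex. Only finitely many positions lie within $r$ of a position which has $\varphi=1$ and a stage $j$ with $R_j<\max(r,10)$. Choose $j_1$ so large that $\omega$ vanishes near their images under $\nu$, and that $R_{j_1-1}\geqslant\max(r,10)$. Then $\alpha=\sum_j\alpha_j$ on the tuples of diameter $\leqslant r$, and the sum converges in $\ell^p$. We compute $\langle\alpha_j,z\rangle$ for $j\geqslant j_1$.

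Multiplying the entries of a tuple on the right by elements of $V_0$ does not change their positions. By (\ref{simplex}), it does not change the value of $\alpha_j$ on the image of a fine simplex. So $\Av$ can be omitted. Next, $m_\sigma=m$ unless $\sigma\subset C$. In that case $\varphi\circ f=1$ on the vertices over $\sigma$, and $\alpha_j$ vanishes there. Thus
$$\langle\alpha_j,z\rangle=\langle f^*\alpha_j,\,mZ\rangle.$$

Put $\phi=\varphi\circ f$ and $\vartheta=f^*(\varepsilon_j'\sigma_j^*)^\sharp$, so that $f^*\alpha_j=d\phi\cup\vartheta$. Let $\tilde x$ be a vertex of a fine simplex near $\Omega_j$ on which $\phi$ is not identically zero, and let $\gamma=\pi(f(\tilde x))$. Apply Lemma \ref{transport} to the path $u_\gamma$, which has no $\tau$-edge. It shows that $\tilde\nu(f(\tilde x))$ is, modulo $L_j$, a vertex of the carrier of $\tilde x$.

So on these simplices $\tilde\nu\circ f$ is, modulo $L_j$, a simplicial approximation of the identity with values over $W$. Since $\dim W=n$, the cochain $\vartheta$ is closed there. Hence $f^*\alpha_j=d(\phi\cup\vartheta)$, and $\phi\cup\vartheta$ has finite support.

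On $\widetilde W$ we have $\phi=1$. A simplicial approximation of the identity is a left inverse of subdivision on oriented chains. Since the coefficient of $\partial Z$ over $\sigma_j$ is $w_j$, we obtain
$$\langle\alpha_j,z\rangle=\langle\vartheta,\,m\,\partial Z\rangle=\langle\varepsilon_j',\,mw_j\rangle.$$

Finally, consider the homomorphism $N\to{\bf F}_2[\Gamma]$ that kills $B_0$ and sends each lamp to its position. It maps the support of $\varepsilon_j'$ into the span of the non-reserved positions. It kills the support of $w_j$, and it embeds $V'$ in the span of the reserved positions. So only the value of $m$ at the identity contributes, and
$$\langle\alpha,z\rangle=m(1)\sum_{j\geqslant j_1}\langle\varepsilon_j',w_j\rangle\geqslant m(1)\,v_{j_1}(1)\,w_{j_1}(1)>0,$$
by Lemma \ref{percolation} and the non-negativity of the $\varepsilon_j'$ and $w_j$.
\end{proof}

\end{document}
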